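\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\rk}{\operatorname{rank}}

\title{One definable decomposition for all widths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The treewidth of a graph is the least width of a tree decomposition for it.
We construct a single transduction in monadic second-order logic (MSO) that maps every graph, given by its incidence representation, to a tree decomposition of width $2^{O(k)}$, where $k$ is its treewidth.
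The formulas, the number of colors, and the number of copies are independent of~$k$.
In the same way, a single formula without parameters defines a decomposition of width $2^{O(k)}$ in every linearly ordered graph of rankwidth $k$, and another does so in every linearly ordered matroid of branchwidth $k$.
\end{abstract}

\tableofcontents

\paragraph*{AI Declaration.}
The results and the text of this paper were produced by an AI system, starting from the paper of Siebertz~\cite{siebertz}.

\section{Introduction}

\subsection{Motivation and our results}

A decomposition of bounded width turns a graph into a labeled tree, and questions of monadic second-order logic (MSO) about the graph into questions about tree automata~\cite{courcelle1,book}.
To transfer results in the opposite direction, the logic has to find such a decomposition inside the graph.
This is the main difficulty in Courcelle's conjecture that the recognizable properties of graphs of bounded treewidth are definable in MSO with modular counting (CMSO).

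Boja\'nczyk and Pilipczuk proved the conjecture by giving, for every $k$, an MSO transduction that constructs tree decompositions of bounded width for the graphs of treewidth at most $k$~\cite{bp}.
They later made the width optimal~\cite{optimizing}.
Boja\'nczyk, Grohe, and Pilipczuk obtained definable decompositions for bounded linear cliquewidth~\cite{bgp}, and there are corresponding results for matroids of bounded pathwidth over a finite field~\cite{category,matroidpw}.
Kalampakas treated graphs of rankwidth two~\cite{ranktwo}.
Most recently, Siebertz gave a transduction for every bound on cliquewidth, or equivalently on rankwidth~\cite{siebertz}.

In all of these results the width is fixed first, and the transduction is chosen afterwards.
The general proofs use Simon's factorization theorem~\cite{simon} for a semigroup that grows with $k$, and the proof in~\cite{siebertz} also uses two nested inductions.
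Each level spends new colors and new quantifiers.
One might expect this dependence to be necessary.
A fixed number of colors cannot give distinct names to the vertices of a bag, and a fixed formula cannot in general compare the orders of two cuts.

We show that the transduction can be chosen first.
Throughout the paper, put
\[
 w(k)=36k^2\cdot 81^k .
\]
As in~\cite{bp,optimizing}, the input in our first theorem is the incidence representation of a graph, without any further structure.

\begin{theorem}\label{thm:tw}
There is one MSO transduction $\mathsf D$ that has an output on the incidence representation of every graph.
For every $k\geq1$, each output of $\mathsf D$ on a graph $G$ of treewidth less than $k$ is a tree decomposition of $G$ whose bags have at most $2w(k)$ vertices.
\end{theorem}

The construction works for arbitrary connectivity functions, and so it also applies to dense graphs and to matroids.
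Here we can use a linear order on the ground set, as Courcelle did for modular and split decompositions~\cite{courcelle10,courcelle16}.
The order is arbitrary and need not be related to any good decomposition.

\begin{theorem}\label{thm:ordered}
There is one MSO formula $\varphi(X)$ without parameters such that, for every $k\geq1$ and every linearly ordered graph of rankwidth at most $k$ in the adjacency representation, the sets satisfying $\varphi$ are the leaf sets of the subtrees of a rooted rank decomposition of width at most $w(k)$.
One MSO transduction without colors constructs this decomposition.

The same statements hold for branch decompositions of linearly ordered matroids, given by their independent sets.
The matroids need not be representable.
\end{theorem}

For graphs, the order can be replaced by quantification over edge sets together with a predicate for even cardinality.

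\begin{theorem}\label{thm:rw}
There is one transduction in MSO with a parity predicate that has an output on the incidence representation of every graph.
For every $k\geq 1$, each output on a graph $G$ of rankwidth at most $k$ is a rooted tree with leaf set $V(G)$, every binary refinement of which is a rank decomposition of width at most $w(k)$.
\end{theorem}

To our knowledge, no decomposition theorem with a transduction independent of the width was known for any of these parameters, with any bound on the output width.
The theorems apply to all inputs at once, including classes whose width grows with the number of vertices.
For fixed $k$, Theorem~\ref{thm:tw} gives a short new proof of the decomposition theorem behind Courcelle's conjecture.
The proof uses neither factorization forests nor an induction on the width, and the decomposition is given by an explicit formula.
It also follows that the quantifier alternation hierarchy of CMSO collapses on bounded treewidth to a level independent of the bound (Corollary~\ref{cor:alternation}).

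One case remains open.
The transductions of Siebertz work on the adjacency representation without an order.
We do not obtain a single transduction in that setting, so our theorems do not imply his.
We return to this in Section~\ref{sec:open}.

\subsection{Sketch of the proof}

Suppose first that $G$ is a path and that its vertices carry an arbitrary linear order.
Delete the vertices one at a time in this order.
At each moment the remaining vertices form a collection of subpaths, and each deletion splits one of them.
The subpaths that ever occur are nested or disjoint, and each has cut-rank at most two.
They form the Cartesian tree of the order~\cite{vuillemin}.
Although we described this tree by a process, MSO can define it directly, since its nodes are the maximal subpaths within the suffixes of the order.

\paragraph{Titanic sets in place of subpaths.}
A set is \emph{titanic} if it is not the union of three subsets of smaller order~\cite{rs10}.
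If the branchwidth is at most $k$, then every titanic set has order at most $2k$ (Lemma~\ref{lem:order}).
Thus a condition that does not mention $k$ selects sets of small order.
We take the maximal titanic subsets of every suffix.

Unlike subpaths, these sets can overlap.
The main observation is that two of them, even from different suffixes, are either nested or meet in a part that is \emph{small} in each of them, that is, contained in a subset of smaller order (Lemma~\ref{lem:crossing}).

\paragraph{Cells.}
We make no attempt to choose among overlapping sets.
At each moment, we put two remaining elements in the same \emph{cell} if they belong to the same maximal titanic sets among all those seen so far.
The cells of later moments refine those of earlier moments, so they form a tree.
A cell is a Boolean combination of arbitrarily many sets.
Nevertheless, its order is at most $2k$, and every union of cells inside one of the current maximal titanic sets has order $O(k^2)$ (Lemma~\ref{lem:cells}).
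After one deletion, what remains of a cell is covered by $2^{O(k)}$ titanic sets.
This bounds the width of the tree.

\paragraph{Removing $k$ and the order.}
To recognize titanic sets, we only need to decide whether a given subset of $X$ is small in $X$.
By the theorems of Menger and Edmonds, it fails to be small exactly when it can be linked to the whole boundary of $X$.
Such a linkage is described by one set, whatever its size (Section~\ref{sec:linking}).

Finally, the suffixes can be replaced by any nested family whose splits cut titanic sets into parts of bounded order.
The subtrees of a depth-first search forest have this property, and on the incidence representation a transduction can guess such a forest.

\section{Preliminaries: connectivity, hierarchies, and transductions}
\label{sec:prelim}

Graphs are finite, simple, and nonempty.
A \emph{connectivity system} $(V,\lambda)$ consists of a finite nonempty set $V$ and a function $\lambda\colon 2^V\to\mathbb N$ with $\lambda(\varnothing)=0$ that is symmetric and submodular:
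\[
 \lambda(A)=\lambda(V\setminus A),\qquad
 \lambda(A\cap B)+\lambda(A\cup B)\leq\lambda(A)+\lambda(B).
\]
We call $\lambda(A)$ the \emph{order} of $A$.
Applying submodularity to $A$ and $V\setminus B$ gives \emph{posimodularity},
\[
 \lambda(A\setminus B)+\lambda(B\setminus A)\leq\lambda(A)+\lambda(B).
\]
In particular, each of $A\cup B$, $A\cap B$, and $A\setminus B$ has order at most $\lambda(A)+\lambda(B)$.

A \emph{branch decomposition} is a tree with leaf set $V$ and degrees at most three.
Each of its edges splits $V$ into two sides, and its width is the largest order of such a side.
The \emph{branchwidth} is the least width of a branch decomposition, and it is zero if $|V|=1$.
It bounds the order of every singleton.

We use three connectivity systems.
\begin{itemize}
\item \emph{Boundaries.}
For a graph $G$, let $\Omega=V(G)\cup E(G)$.
An edge \emph{touches} its two ends, and a vertex touches itself.
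For $X\subseteq\Omega$, let $V(X)$ be the set of vertices touched by members of $X$, and put $\partial X=V(X)\cap V(\Omega\setminus X)$.
Then $\beta(X)=|\partial X|$ is a connectivity function on~$\Omega$.
\item \emph{Cut-rank.}
Let $A_G$ be the adjacency matrix of $G$ over $\mathbb F_2$.
For $X\subseteq V(G)$, put $\rho(X)=\rk A_G[X,V(G)\setminus X]$.
The branch decompositions for $\rho$ are the \emph{rank decompositions} of $G$, and its branchwidth is the \emph{rankwidth} of $G$~\cite{oumseymour}.
\item \emph{Matroids.}
For a matroid $M$ with nonempty ground set $E$ and rank function $r$, put $\lambda_M(X)=r(X)+r(E\setminus X)-r(E)$.
We take the branchwidth of $M$ to be that of $\lambda_M$.
Some authors add one.
\end{itemize}
For $\rho$ and $\lambda_M$, every singleton has order at most one.

A \emph{hierarchy} on $V$ is a family of nonempty subsets that contains $V$ and all singletons and whose members are pairwise nested or disjoint.
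The \emph{children} of a member are the maximal members properly contained in it.
They partition it unless it is a singleton, and this defines a rooted tree with leaf set $V$, the \emph{inclusion tree}.
The \emph{width} of a hierarchy is the largest order of a union of children of one member.
Every way of refining the inclusion tree to a binary tree gives a branch decomposition of at most this width.

The following relation with tree decompositions is standard~\cite{rs10}.
We give the proof in Appendix~\ref{app:bags}.

\begin{lemma}\label{lem:bags}
If $G$ has treewidth less than $k$, then $(\Omega,\beta)$ has branchwidth at most $k$.
Conversely, consider a hierarchy on $\Omega$ of width at most $w\geq1$.
Put each vertex $u$ in the bags of the minimal subtree of the inclusion tree that contains all leaves touching $u$.
This is a tree decomposition of $G$ with bags of size at most $2w$.
\end{lemma}

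The \emph{adjacency representation} of $G$ has universe $V(G)$ and the adjacency relation.
The \emph{incidence representation} has universe $\Omega$ and the incidence relation, so that MSO can quantify over edge sets.
A matroid is represented by its ground set with a predicate on sets that expresses independence.
An \emph{ordered} structure also has a linear order on its universe.
On ordered structures, MSO can express that a set has even cardinality.

An \emph{MSO transduction} is a finite composition of steps that add an arbitrary unary predicate (a \emph{color}), discard structures violating an MSO sentence, make a fixed number of copies of the universe, or redefine the relations and the universe by MSO formulas~\cite{book,optimizing}.
To turn a definable family of sets into a tree, we use the following theorem of Campbell and K\"ohler~\cite[Theorem~2 and Section~3]{laminar}.

\begin{theorem}\label{thm:laminar}
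There is one MSO transduction that, given a set $V$ and a predicate on sets describing a hierarchy on $V$, constructs its inclusion tree, with the elements of $V$ as the leaves.
\end{theorem}

\section{Maximal titanic sets}
\label{sec:titanic}

In this section and the next, $(V,\lambda)$ is a connectivity system of branchwidth at most $k$, where $k\geq1$.

A set $A\subseteq V$ is \emph{small in} $X$ if there is a set $B$ with $A\cap X\subseteq B\subseteq X$ and $\lambda(B)<\lambda(X)$.
Every subset of such a set $A$ is again small in $X$.
A nonempty set $X$ is \emph{titanic} if it is not the union of three subsets of order less than $\lambda(X)$, where repetitions are allowed.
Equivalently, no three sets that are small in $X$ cover $X$.
Every singleton is titanic.
This is the form of the notion of Robertson and Seymour~\cite{rs10} in which covers replace partitions; see~\cite[Lemma~3.2]{hlinenyoum}.

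\subsection{Three facts about titanic sets}

The arguments in this subsection are known.
The first appears in~\cite{siebertz}.
The second is a balancing argument in the style of~\cite{rs13}.
Korhonen uses analogues of both for well-linked sets in his dynamic treewidth algorithm~\cite{korhonen}.
The third is one half of the uncrossing in~\cite[Lemma~4.4]{ggw}.

\begin{lemma}\label{lem:cover}
Every set $Z\subseteq V$ is the union of at most $3^{\lambda(Z)}$ titanic sets.
\end{lemma}
\begin{proof}
This is clear if $Z$ is empty or titanic.
Otherwise $Z$ is the union of three sets of order at most $\lambda(Z)-1$, and we apply induction to them.
\end{proof}

\begin{lemma}\label{lem:order}
Every titanic set has order at most $2k$.
\end{lemma}
\begin{proof}
Let $\lambda(X)>2k$, and take a branch decomposition of width at most $k$.
For an edge with sides $Z,Z'$ we have
\[
 \lambda(Z\setminus X)+\lambda(Z'\setminus X)\geq\lambda(V\setminus X)>2k.
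\]
Name the sides so that $\lambda(Z'\setminus X)>k$, and direct the edge towards $Z'$.
Then $\lambda(Z\cup X)=\lambda(Z'\setminus X)>\lambda(Z)$, and submodularity gives $\lambda(Z\cap X)<\lambda(X)$.

No edge points towards a leaf, since sets with at most one element have order at most~$k$.
Hence all edges at some internal node point towards it.
The at most three branches at this node cover $V$, and each meets $X$ in a set of order less than $\lambda(X)$.
So $X$ is not titanic.
\end{proof}

\begin{lemma}\label{lem:subtract}
If $X$ is titanic and $S$ is small in $X$, then $\lambda(S\setminus X)\leq\lambda(S)$.
\end{lemma}
\begin{proof}
The sets $S$ and $X\setminus S$ cover $X$, so $\lambda(X\setminus S)\geq\lambda(X)$.
Now apply posimodularity to $S$ and $X$.
\end{proof}

\subsection{How maximal titanic sets overlap}

For $U\subseteq V$, let $\cM(U)$ be the family of inclusion-maximal titanic subsets of $U$.
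Orders are always measured in $(V,\lambda)$.
Since singletons are titanic, $\cM(U)$ covers $U$.

\begin{lemma}\label{lem:intersect}
Let $X\in\cM(U)$ and $S\subseteq U$.
If $S\not\subseteq X$, then $\lambda(S\cap X)<\lambda(S)$.
\end{lemma}
\begin{proof}
By submodularity, it suffices to show that $\lambda(S\cup X)>\lambda(X)$.
Suppose otherwise.
Then the minimum order among the sets between $X$ and $U$ is attained by a set $X'\neq X$.
Let $B\subseteq X'$ have order less than $\lambda(X')$.
The choice of $X'$ gives $\lambda(B\cup X)\geq\lambda(X')>\lambda(B)$, and hence
\[
 \lambda(B\cap X)\leq\lambda(B)+\lambda(X)-\lambda(B\cup X)<\lambda(X).
\]
Three such sets $B$ therefore cannot cover $X$, and so they cannot cover $X'$.
Thus $X'$ is titanic, contrary to the maximality of $X$.
\end{proof}

In the next lemma only one of the two sets has to be maximal, but the conclusion is symmetric.
This allows us to compare sets from different suffixes.

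\begin{lemma}\label{lem:crossing}
Let $X\in\cM(U)$, and let $Y\subseteq U$ be titanic with $Y\not\subseteq X$.
Then $X$ is small in $Y$, and $Y$ is small in $X$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:intersect} gives $\lambda(X\cap Y)<\lambda(Y)$, which is the first assertion.
Extend $Y$ to a set $Y'\in\cM(U)$.
Then $Y'\neq X$, so $X\not\subseteq Y'$ by the maximality of $X$.
Lemma~\ref{lem:intersect}, now applied to the maximal set $Y'$, gives $\lambda(X\cap Y')<\lambda(X)$.
Since $X\cap Y\subseteq X\cap Y'$, the second assertion follows.
\end{proof}

\section{From a tame hierarchy to a decomposition}
\label{sec:cells}

\subsection{The cells of a chain}

Let $U_0\supseteq U_1\supseteq\cdots\supseteq U_t=U$ be subsets of $V$, and put $\cN=\cM(U_0)\cup\cdots\cup\cM(U_t)$.
Two elements of $U$ are equivalent if they belong to the same members of $\cN$.
The equivalence classes are the \emph{cells} of the chain.
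Each member of $\cN$ either contains a given cell or is disjoint from it.
In particular, every member of $\cM(U)$ is a union of cells, and every cell lies in such a member.

The sets $U_i$ may have arbitrarily large order, and the following bounds do not depend on the length of the chain.

\begin{lemma}\label{lem:cells}
Every cell has order at most $2k$.
For every $Y\in\cM(U)$, every union of cells contained in $Y$ has order at most $12k^2$.
\end{lemma}
\begin{proof}
Fix $Y\in\cM(U)$.
All cells in this proof are cells contained in $Y$.
Let $\cX$ consist of the members of $\cN$ that do not contain $Y$.
Any two distinct cells are separated by a member of $\cX$.
Since $Y$ is a titanic subset of every $U_i$, Lemma~\ref{lem:crossing} shows that each $X\in\cX$ is small in $Y$ and that $Y$ is small in $X$.

Call a set \emph{basic} if it has the form $Y\cap X_1\cap\cdots\cap X_m$ with $m\geq0$ and $X_1,\ldots,X_m\in\cX$.
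For $m\geq1$ such a set is small in $Y$.

\smallskip
\noindent\emph{Subtracting a basic set.}
We first show that $\lambda(Y\setminus I)\leq\lambda(Y)$ for every basic set $I$, by induction on $m$.
The case $m=0$ is trivial, and the case $m=1$ is Lemma~\ref{lem:subtract}.
For $m\geq2$, write $I=I'\cap X_m$, where $I'$ is the basic set given by $X_1,\ldots,X_{m-1}$.
The set $(Y\setminus I')\cap(Y\setminus X_m)$ covers $Y$ together with the two small sets $I'$ and $X_m$.
Its order is therefore at least $\lambda(Y)$.
Both $Y\setminus I'$ and $Y\setminus X_m$ have order at most $\lambda(Y)$, so by submodularity their union $Y\setminus I$ has order at most $\lambda(Y)$.

We deduce that
\begin{equation}\label{eq:subtract}
 \lambda(S\setminus I)\leq\lambda(S)
 \qquad\text{for every $S\subseteq Y$ and every basic set $I$.}
\end{equation}
This is trivial for $I=Y$.
Otherwise $I$ is small in $Y$, and it covers $Y$ together with $S\cup(Y\setminus I)$.
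Hence $\lambda(S\cup(Y\setminus I))\geq\lambda(Y)\geq\lambda(Y\setminus I)$.
Submodularity for $S$ and $Y\setminus I$ gives~\eqref{eq:subtract}.

\smallskip
\noindent\emph{The levels of the cells.}
For a cell $C$, let $I(C)$ be the intersection of $Y$ with all members of $\cX$ that contain $C$.
We call $\lambda(I(C))$ the \emph{level} of $C$.
By Lemma~\ref{lem:intersect}, intersecting a subset of $U$ with a member of $\cN$ either leaves it unchanged or decreases its order.
Thus every level is at most $\lambda(Y)$, which is at most $2k$ by Lemma~\ref{lem:order}.

The set $I(C)$ is a union of cells.
Let $D\neq C$ be one of them.
Then $D$ lies in all members of $\cX$ that contain $C$, and therefore also in a member that does not contain $C$.
So $I(D)$ arises from $I(C)$ by further intersections, at least one of which changes the set.
The level of $D$ is thus smaller than that of $C$.

Let $L_j$ be the union of all cells of level less than $j$.
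We have just shown that $L_j$ is also the union of the basic sets $I(D)$ for these cells $D$, and that
\[
 C=I(C)\setminus L_j\qquad\text{for every cell $C$ of level $j$.}
\]
Repeated use of~\eqref{eq:subtract} gives $\lambda(C)\leq\lambda(I(C))\leq2k$.
This proves the first assertion.

\smallskip
\noindent\emph{Unions of cells.}
Let $W_j$ be a union of cells of level $j$, and let $J$ be the union of the sets $I(C)$ for these cells.
Then
\[
 W_j=J\setminus L_j=(Y\setminus L_j)\setminus(Y\setminus J).
\]
By~\eqref{eq:subtract}, both $Y\setminus L_j$ and $Y\setminus J$ have order at most $\lambda(Y)\leq2k$.
Hence $\lambda(W_j)\leq4k$.
There are at most $2k+1$ levels, so an arbitrary union of cells has order at most $4k(2k+1)\leq12k^2$.
\end{proof}

\subsection{The cell hierarchy}

Let $b\geq 0$.
A hierarchy $\cF$ on $V$ is \emph{$b$-tame} if
\[
 \lambda(X\cap A)\leq b
\]
whenever $F\in\cF$, the set $X\subseteq F$ is titanic, and $A$ is a union of children of $F$.
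This does not bound the orders of the members of $\cF$ themselves.

The \emph{cells of $F\in\cF$} are the cells of the chain formed by all members of $\cF$ that contain~$F$.
The \emph{cell hierarchy} $\cF^*$ consists of
\begin{itemize}
\item the set $V$,
\item all cells of members of $\cF$, and
\item all nonempty sets $C\cap F'$, where $C$ is a cell of some $F\in\cF$ and $F'$ is a child of $F$.
\end{itemize}

\begin{theorem}\label{thm:cells}
If $(V,\lambda)$ has branchwidth at most $k\geq1$ and $\cF$ is $b$-tame, then $\cF^*$ is a hierarchy of width at most $12k^2\cdot3^{2k+b}$.
For $b=2k+1$, this bound equals $w(k)$.
\end{theorem}
\begin{proof}
We arrange the members of $\cF^*$ in a tree $T$ with two kinds of nodes.
Each node is a pair whose first component is its \emph{label}.
The root is the \emph{entry node} $(V,V)$.
The children of an entry node $(Z,F)$ are the \emph{cell nodes} $(C,F)$ for the cells $C$ of $F$ contained in $Z$.
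The children of a cell node $(C,F)$ are the entry nodes $(C\cap F',F')$ for the children $F'$ of $F$ that meet $C$.

The chain for a child $F'$ extends the chain for $F$.
Hence each cell of $F'$ lies in one cell of $F$, and $C\cap F'$ is a union of cells of $F'$.
It follows that the labels of $T$ are exactly the members of $\cF^*$, and that the label of each internal node is partitioned by the labels of its children.
The leaves are the cell nodes of the singleton members of $\cF$.
Thus $\cF^*$ is a hierarchy.
The children of a nonsingleton $Z\in\cF^*$ are the labels of the children of the lowest node labeled $Z$.
It remains to bound the order of a union of labels of children of one node of~$T$.

Consider first a cell node $(C,F)$.
Such a union has the form $C\cap A$, where $A$ is a union of children of $F$.
Choose $Y\in\cM(F)$ containing $C$.
By Lemma~\ref{lem:cells} and tameness,
\[
 \lambda(C\cap A)=\lambda\bigl(C\cap(Y\cap A)\bigr)\leq\lambda(C)+\lambda(Y\cap A)\leq2k+b.
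\]
In particular, the label of every entry node has order at most $2k+b$, since this also holds for the root.

Now consider an entry node $(Z,F)$.
By Lemma~\ref{lem:cover}, the set $Z\subseteq F$ is a union of $m\leq3^{2k+b}$ titanic sets.
Extend them to sets $Y_1,\ldots,Y_m\in\cM(F)$.
Let $W\subseteq Z$ be a union of cells of $F$.
Each $W\cap Y_i$ is a union of cells of $F$ contained in $Y_i$, so Lemma~\ref{lem:cells} gives
\[
 \lambda(W)\leq\sum_{i=1}^m\lambda(W\cap Y_i)\leq12k^2\cdot3^{2k+b}.
 \qedhere
\]
\end{proof}

The numbers $k$ and $b$ occur only in the analysis.
The definition of $\cF^*$ involves neither of them, and it makes no choices.

\begin{proposition}\label{prop:definable}
There is one MSO formula that defines membership in $\cF^*$ from predicates for ``$F\in\cF$'' and for ``$A\subseteq X$ and $A$ is small in $X$''.
\end{proposition}
\begin{proof}
A set $X$ is titanic if and only if it is nonempty and is not the union of three subsets that are small in $X$.
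One more set quantifier defines $X\in\cM(U)$.
Elements $x,y$ of $F\in\cF$ lie in the same cell of $F$ if and only if
\[
 \forall U\,\forall X\,
 \bigl((U\in\cF\wedge F\subseteq U\wedge X\in\cM(U))\rightarrow(x\in X\leftrightarrow y\in X)\bigr).
\]
We can therefore say that $C$ is a cell of $F$.
The child relation of $\cF$ is definable from inclusion, and the three cases in the definition of $\cF^*$ give the formula.
\end{proof}

\section{Defining small sets without a bound on the order}
\label{sec:linking}

The definition of a small set compares two numbers of unbounded size.
For each of our three connectivity functions, a min-max theorem replaces this comparison by the existence of a linkage.

\subsection{Boundaries}

\begin{lemma}\label{lem:menger}
Let $A\subseteq X\subseteq\Omega$.
Then $A$ is not small in $X$ with respect to $\beta$ if and only if there is a set $P\subseteq E(G)$ such that the vertices of $\partial X$ lie in distinct components of $(V(G),P)$, each of which meets $V(A)$.
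In particular, one MSO formula defines smallness on the incidence representations of all graphs.
\end{lemma}
\begin{proof}
Such a set $P$ exists if and only if there are $|\partial X|$ vertex-disjoint paths from $V(A)$ to $\partial X$, where a path may consist of one vertex.

Suppose these paths exist, and let $A\subseteq B\subseteq X$.
Each path starts in $V(B)$ and ends in $V(\Omega\setminus B)$.
Its last vertex in $V(B)$ is either its end or is touched by an edge outside $B$, so this vertex belongs to $\partial B$.
Hence $\beta(B)\geq\beta(X)$.

Suppose the paths do not exist.
By Menger's theorem, a set $S$ of fewer than $|\partial X|$ vertices meets every path from $V(A)$ to $\partial X$.
Let $R$ be the set of vertices reachable from $V(A)\setminus S$ in $G-S$.
Then $R\cap\partial X=\varnothing$.
A vertex of $V(X)\setminus\partial X$ is touched only by members of $X$, and its neighbors lie in $V(X)$.
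Following the paths from $V(A)\subseteq V(X)$, we see that every element touching a vertex of $R$ belongs to $X$.
Let $B$ consist of these elements together with $A$.
Then $A\subseteq B\subseteq X$ and $V(B)\subseteq R\cup S$, while no vertex of $R$ lies in $\partial B$.
Thus $\partial B\subseteq S$, and $A$ is small in $X$.
\end{proof}

\subsection{Matroids and cut-rank}

The next lemma is a case of Tutte's linking theorem~\cite{tutte}.
We use its usual derivation from the matroid intersection theorem of Edmonds~\cite{edmonds}.
That theorem says that, for matroids with rank functions $r_1,r_2$ on a set $D$, the largest common independent set has size $\min_{S\subseteq D}\bigl(r_1(S)+r_2(D\setminus S)\bigr)$.

\begin{lemma}\label{lem:tutte}
Let $M$ be a matroid on $E$, let $A\subseteq X\subseteq E$, and put $O=E\setminus X$.
Then $A$ is not small in $X$ with respect to $\lambda_M$ if and only if there is a set $C\subseteq X\setminus A$ with
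\[
 r(A\cup C)=r(X)\qquad\text{and}\qquad r(O\cup C)=r(O)+|C|.
\]
In particular, one MSO formula defines smallness in all matroids.
\end{lemma}
\begin{proof}
Suppose $C$ exists, and let $A\subseteq B\subseteq X$.
The two equations give
\[
 r(B)\geq r(X)-|C\setminus B|,\qquad r(E\setminus B)\geq r(O)+|C\setminus B|.
\]
Adding them shows that $\lambda_M(B)\geq\lambda_M(X)$.

Conversely, suppose that $A$ is not small in $X$.
Let $r_1,r_2$ be the rank functions of $M/A$ and $M/O$, restricted to $D=X\setminus A$.
For every $S\subseteq D$,
\begin{align*}
 r_1(S)+r_2(D\setminus S)
 &=\lambda_M(A\cup S)+r(E)-r(A)-r(O)\\
 &\geq\lambda_M(X)+r(E)-r(A)-r(O)=r(X)-r(A).
\end{align*}
So there is a common independent set $C$ of size $r(X)-r(A)$, and it satisfies both equations.

The first equation says that $A\cup C$ contains a maximal independent subset of $X$.
The second says that $J\cup C$ is independent for some maximal independent subset $J$ of $O$.
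Both conditions are expressible in MSO.
\end{proof}

For cut-rank we pass to a binary matroid, as is usual in the study of rankwidth~\cite{oum,hlinenyoum}.

\begin{lemma}\label{lem:cutrank}
One formula of MSO with a parity predicate defines smallness with respect to $\rho$ on the adjacency representations of all graphs.
On ordered graphs, the parity predicate is not needed.
\end{lemma}
\begin{proof}
Write $V=V(G)$, and let $M$ be the binary matroid of the columns of the matrix $(\mathrm{Id}\mid A_G)$.
Its subsets are pairs $(S,T)$ of vertex sets, where $S$ selects columns of the identity matrix and $T$ selects columns of $A_G$.
The rank of $(S,T)$ is $|S|+\rk A_G[V\setminus S,T]$.
Therefore
\[
 \lambda_M(S,T)=\rk A_G[V\setminus S,T]+\rk A_G[S,V\setminus T].
\]
Since $A_G$ is symmetric, we have $\lambda_M(S,T)=\lambda_M(T,S)$ and $\lambda_M(S,S)=2\rho(S)$.
Submodularity for $(S,T)$ and $(T,S)$ now gives
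\begin{equation}\label{eq:double}
 \lambda_M(S,T)\geq\rho(S\cap T)+\rho(S\cup T).
\end{equation}

Let $A\subseteq X\subseteq V$.
We claim that $A$ is small in $X$ with respect to $\rho$ if and only if $(A,A)$ is small in $(X,X)$ with respect to $\lambda_M$.
A witness $B$ for the first statement gives the witness $(B,B)$ for the second.
Given a witness $(S,T)$ for the second, both $S\cap T$ and $S\cup T$ lie between $A$ and $X$, and by~\eqref{eq:double} one of them has cut-rank less than $\rho(X)$.

It remains to translate the formula of Lemma~\ref{lem:tutte}, using two set variables for each set of matroid elements.
A pair $(S,T)$ is independent if and only if, for every nonempty $T_0\subseteq T$, some vertex outside $S$ has an odd number of neighbors in $T_0$.
This is expressible with a parity predicate, and hence also with a linear order.
\end{proof}

\section{The final transductions}
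\label{sec:final}

In each case it now suffices to define a $(2k+1)$-tame hierarchy by a formula that does not depend on $k$.

\subsection{Ordered graphs and matroids}

\begin{proof}[Proof of Theorem~\ref{thm:ordered}]
Let $\lambda$ be the cut-rank function of the graph or the connectivity function of the matroid, and let $V$ be its ground set.
Let $\cF$ consist of the singletons and the suffixes $\{x\in V:x\geq v\}$ for $v\in V$.
A nonsingleton suffix $F$ with least element $v$ has the children $\{v\}$ and $F\setminus\{v\}$.
If $X\subseteq F$ is titanic and $A$ is a union of children, then $X\cap A$ is one of $\varnothing$, $\{v\}$, $X\setminus\{v\}$, and $X$.
By Lemma~\ref{lem:order} and $\lambda(\{v\})\leq1$, its order is at most $2k+1$.
So $\cF$ is $(2k+1)$-tame.

By Theorem~\ref{thm:cells}, the hierarchy $\cF^*$ has width at most $w(k)$.
By Proposition~\ref{prop:definable}, together with Lemma~\ref{lem:cutrank} or Lemma~\ref{lem:tutte}, it is defined by a fixed MSO formula without parameters.
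Order the children of each member by their least elements, and add the union of every nonempty initial segment of children.
The result is a binary hierarchy of width at most $w(k)$, and it is again defined by a fixed formula $\varphi$.

To construct its inclusion tree, represent a nonsingleton member $Z$ by a second copy of the least element $x$ of the child of $Z$ that does not contain $\min Z$.
We recover $Z$ as the smallest member containing $x$ and an element less than $x$.
Thus the representation is injective and definable, and inclusion defines the tree.
\end{proof}

\subsection{Graphs without an order}

A rooted spanning forest of $G$ is \emph{normal} if every edge of $G$ joins a vertex to one of its ancestors.
Depth-first search produces such a forest in every graph.
As observed by Courcelle~\cite{courcelle8}, a transduction on the incidence representation can guess its edges and roots, verify that it is normal, and define its ancestor relation.
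For a vertex $v$, let $D_v$ be the set of its descendants, including $v$.

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Guess a normal spanning forest.
For each vertex $v$, let $F_v\subseteq\Omega$ be the set of elements that touch a vertex of $D_v$.
If $u$ is a descendant of $v$, then $F_u\subseteq F_v$.
If $u$ and $v$ are incomparable, then no edge joins $D_u$ to $D_v$, so $F_u$ and $F_v$ are disjoint.
The sets $F_v$, together with $\Omega$ and the singletons, therefore form a definable hierarchy $\cF$.

Let $G$ have treewidth less than $k$.
By Lemma~\ref{lem:bags}, the system $(\Omega,\beta)$ has branchwidth at most $k$.
We show that $\cF$ is $(2k+1)$-tame.
Let $F\in\cF$ be a nonsingleton member, let $X\subseteq F$ be titanic, and let $A$ be a union of children of $F$.
Consider a vertex $u\in\partial(X\cap A)\setminus\partial X$.
All elements touching $u$ belong to $X$.
In particular $u\in F$, and hence $F_u\subseteq F$.
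If this inclusion were proper, then all elements touching $u$ would lie in one child of $F$.
They would all lie in $X\cap A$ or all lie outside it, contrary to the choice of $u$.
Thus $F_u=F$, which holds for at most one vertex $u$.
By Lemma~\ref{lem:order},
\[
 \beta(X\cap A)\leq\beta(X)+1\leq2k+1.
\]

By Theorem~\ref{thm:cells}, the hierarchy $\cF^*$ has width at most $w(k)$ for every choice of the normal forest.
By Proposition~\ref{prop:definable} and Lemma~\ref{lem:menger}, a fixed formula defines it.
Construct its inclusion tree by Theorem~\ref{thm:laminar}, keeping the input graph on the leaves.
The bags of Lemma~\ref{lem:bags} are MSO-definable in this structure and have at most $2w(k)$ vertices.
None of these steps depends on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rw}]
Guess a normal spanning forest, and let $\cF$ consist of $V(G)$, the sets $D_v$, and the singletons.
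If $F=D_v$, then every edge between different children of $F$ has $v$ as an end.
If $F=V(G)$ is not of this form, there are no such edges.
Let $X\subseteq F$ be titanic and let $A$ be a union of children of $F$.
The matrix $A_G[X\cap A,X\setminus A]$ has all its nonzero entries in one row or one column.
Therefore $\rho(X\cap A)\leq\rho(X)+1\leq2k+1$.
By Theorem~\ref{thm:cells}, the hierarchy $\cF^*$ has width at most $w(k)$.
Proposition~\ref{prop:definable}, Lemma~\ref{lem:cutrank}, and Theorem~\ref{thm:laminar} give a fixed transduction that constructs its inclusion tree.
\end{proof}

\subsection{Recognizability and quantifier alternation}

For fixed $k$, we may discard the outputs of $\mathsf D$ that have a bag with more than $2w(k+1)$ vertices.
This gives the transduction of~\cite[Theorem~2.4]{bp}, from which Boja\'nczyk and Pilipczuk deduce Courcelle's conjecture.
In the resulting sentence for a recognizable property, the formulas that find the decomposition are now the same for all widths and all properties.
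One consequence is the following bound, which we prove in Appendix~\ref{app:alternation}.
We count blocks of consecutive existential or consecutive universal quantifiers, of either order, and regard the counting predicates as atomic.

\begin{corollary}\label{cor:alternation}
There is a constant $c$ such that, for every $k$, every CMSO sentence on the incidence representation is equivalent, on graphs of treewidth at most $k$, to a prenex CMSO sentence with at most $c$ quantifier blocks.
\end{corollary}

\section{The adjacency representation without an order}
\label{sec:open}

We have not decided whether one transduction works for all rankwidths on the unordered adjacency representation.
If a parity predicate is allowed, our results reduce this question to a weaker one.
By Theorem~\ref{thm:cells}, Proposition~\ref{prop:definable}, and Lemma~\ref{lem:cutrank}, it suffices to define, with a fixed formula and a fixed number of colors, a hierarchy that is $b$-tame for some $b$ depending only on the rankwidth.
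The members of this hierarchy may have arbitrarily large cut-rank.

Neither of our two sources of tame hierarchies is available in this setting.
In a large clique, a fixed number of colors leaves an automorphism that exchanges two vertices.
Hence no linear order is definable there, and neither is a normal spanning tree, which in a clique is a Hamiltonian path.
A second open question is whether the exponential function $w$ can be replaced by a polynomial, while keeping a single transduction.

\appendix
\section{Deferred proofs}

\subsection{Hierarchies and tree decompositions}
\label{app:bags}

\begin{proof}[Proof of Lemma~\ref{lem:bags}]
Take a tree decomposition with bags of size at most $k$.
Attach each $x\in\Omega$ as a new leaf with bag $V(\{x\})$ to a node whose bag contains this set.
Repeatedly remove all other leaves, and split nodes of degree greater than three, repeating their bags.
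The result is a branch decomposition of $\Omega$.
A vertex touched from both sides of a tree edge belongs to the bags at both of its ends, so the width is at most $k$.

For the converse, the bags containing a vertex form a nonempty subtree by definition.
Both ends of an edge $e$ lie in the bag of the leaf $\{e\}$.
So we have a tree decomposition, and its leaf bags have at most two vertices.
Let $Z$ be a nonsingleton member.
A vertex in its bag is touched from two different children of $Z$, or from one child and from $\Omega\setminus Z$.
Select each child independently with probability $1/2$, and let $W$ be the union of the selected children.
Each vertex of the bag lies in $\partial W$ with probability at least $1/2$.
Since $|\partial W|\leq w$ for every selection, the bag has at most $2w$ vertices.
\end{proof}

\subsection{Quantifier alternation}
\label{app:alternation}

\begin{proof}[Proof of Corollary~\ref{cor:alternation}]
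Fix $k$ and a sentence $\psi$.
By a \emph{type} we mean a CMSO type for the quantifier rank and the moduli of $\psi$.
Consider a rooted tree decomposition with bags of size at most $m=2w(k+1)$.
Proceeding from the root, we can color the vertices with $m$ colors so that the colors within each bag are distinct.
For a node $t$, let $G_t$ be the subgraph induced by the bags at and below $t$, with the vertices in the bag of $t$ named by their colors.
These graphs have finitely many types.

By the composition theorem~\cite[Chapter~5]{book}, the type of $G_t$ is determined by the following data.
The first is the colored graph induced by the bag of $t$.
The second is, for each type $\tau$ and each set $S$ of colors, the number of children of type $\tau$ that share with $t$ exactly the vertices with colors in $S$.
Gluing along the bag acts on types as a finite commutative semigroup, so these numbers matter only up to a fixed threshold and modulo a fixed integer.

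We can thus express $\psi$ on the decomposition as follows.
Existentially choose sets that describe the coloring and assign a type to each node.
Require that the coloring is injective on the bags, that the type at every node agrees with the data above, and that the type at the root implies $\psi$.
The test at a node is a Boolean combination of formulas, each with a number of quantifier blocks independent of $k$ and $\psi$.
Indeed, a threshold is expressed by one block of variables for the children, and a congruence by one set variable for them.
A Boolean combination of any number of formulas with at most $d$ blocks has a prenex form with at most $d+1$ blocks.
Hence the whole sentence has a number of blocks bounded by an absolute constant.

Finally, translate this sentence backwards along the fixed transduction $\mathsf D$~\cite[Theorem~7.10]{book}.
The translation quantifies the colors of $\mathsf D$ existentially, adds its fixed filter, and replaces each quantifier by a block of the same kind with fixed guards.
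Each atomic formula becomes a Boolean combination of fixed formulas and counting predicates.
This increases the number of blocks only by a constant depending on $\mathsf D$.
By Theorem~\ref{thm:tw}, the result is equivalent to $\psi$ on graphs of treewidth at most $k$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{category}
M.~Boja\'nczyk.
The category of MSO transductions.
arXiv:2305.18039, 2023.

\bibitem{bgp}
M.~Boja\'nczyk, M.~Grohe, and M.~Pilipczuk.
Definable decompositions for graphs of bounded linear cliquewidth.
\emph{Log. Methods Comput. Sci.} 17(1), 2021.

\bibitem{bp}
M.~Boja\'nczyk and M.~Pilipczuk.
Definability equals recognizability for graphs of bounded treewidth.
In \emph{LICS}, 2016.

\bibitem{optimizing}
M.~Boja\'nczyk and M.~Pilipczuk.
Optimizing tree decompositions in MSO.
\emph{Log. Methods Comput. Sci.} 18(1), 2022.

\bibitem{matroidpw}
R.~Campbell, B.~Guillon, M.~M.~Kant\'e, E.~J.~Kim, and S.~Oum.
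Recognisability equals definability for finitely representable matroids of bounded path-width.
In \emph{LICS}, 2025.

\bibitem{laminar}
R.~Campbell and N.~K\"ohler.
The role of counting quantifiers in laminar set systems.
arXiv:2512.02617, 2025.

\bibitem{courcelle1}
B.~Courcelle.
The monadic second-order logic of graphs I: Recognizable sets of finite graphs.
\emph{Inform. and Comput.} 85, 1990.

\bibitem{courcelle8}
B.~Courcelle.
The monadic second-order logic of graphs VIII: Orientations.
\emph{Ann. Pure Appl. Logic} 72, 1995.

\bibitem{courcelle10}
B.~Courcelle.
The monadic second-order logic of graphs X: Linear orderings.
\emph{Theoret. Comput. Sci.} 160, 1996.

\bibitem{courcelle16}
B.~Courcelle.
The monadic second-order logic of graphs XVI: Canonical graph decompositions.
\emph{Log. Methods Comput. Sci.} 2(2), 2006.

\bibitem{book}
B.~Courcelle and J.~Engelfriet.
\emph{Graph Structure and Monadic Second-Order Logic}.
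Cambridge University Press, 2012.

\bibitem{edmonds}
J.~Edmonds.
Submodular functions, matroids, and certain polyhedra.
In \emph{Combinatorial Structures and Their Applications}, Gordon and Breach, 1970.

\bibitem{ggw}
J.~Geelen, B.~Gerards, and G.~Whittle.
Tangles, tree-decompositions and grids in matroids.
\emph{J. Combin. Theory Ser. B} 99, 2009.

\bibitem{hlinenyoum}
P.~Hlin\v{e}n\'y and S.~Oum.
Finding branch-decompositions and rank-decompositions.
\emph{SIAM J. Comput.} 38, 2008.

\bibitem{ranktwo}
A.~Kalampakas.
Recognizability equals CMSO-definability for graphs of rank-width at most two.
arXiv:2607.10594, 2026.

\bibitem{korhonen}
T.~Korhonen.
Dynamic treewidth in logarithmic time.
In \emph{FOCS}, 2025.

\bibitem{oum}
S.~Oum.
Rank-width and vertex-minors.
\emph{J. Combin. Theory Ser. B} 95, 2005.

\bibitem{oumseymour}
S.~Oum and P.~Seymour.
Approximating clique-width and branch-width.
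\emph{J. Combin. Theory Ser. B} 96, 2006.

\bibitem{rs10}
N.~Robertson and P.~Seymour.
Graph minors X: Obstructions to tree-decomposition.
\emph{J. Combin. Theory Ser. B} 52, 1991.

\bibitem{rs13}
N.~Robertson and P.~Seymour.
Graph minors XIII: The disjoint paths problem.
\emph{J. Combin. Theory Ser. B} 63, 1995.

\bibitem{siebertz}
S.~Siebertz.
Definable decompositions for graphs of bounded cliquewidth.
arXiv:2611.36387, 2026.

\bibitem{simon}
I.~Simon.
Factorization forests of finite height.
\emph{Theoret. Comput. Sci.} 72, 1990.

\bibitem{tutte}
W.~T.~Tutte.
Menger's theorem for matroids.
\emph{J. Res. Nat. Bur. Standards Sect. B} 69B, 1965.

\bibitem{vuillemin}
J.~Vuillemin.
A unifying look at data structures.
\emph{Comm. ACM} 23, 1980.

\end{thebibliography}

\end{document}
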